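\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\dmod}{\operatorname{-mod}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gk}{\widehat{\mathfrak{g}}_\kappa}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
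\newcommand{\cU}{\mathcal{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ind}{\on{Ind}}
\newcommand{\Vect}{\on{Vect}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\HCh}{\on{HCh}}
\newcommand{\st}{\on{s}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{pro}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{re}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Affine Harish-Chandra bimodules with arbitrary ramification]{Affine Harish-Chandra bimodules and Steinberg--Whittaker localization with arbitrary ramification}
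\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campbell and Dhillon identified blocks of affine Harish-Chandra bimodules with categories of bi-Whittaker sheaves, for integral weights at integral noncritical levels. We prove such an equivalence at every noncritical level and for every infinitesimal character, including the wildly ramified ones, which are indexed by irregular formal connections. It follows from a localization theorem for the corresponding blocks of Kac--Moody modules onto flag manifolds of deeper level. We also show that, after extension of scalars, these blocks detect every module and every bimodule.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} For a semisimple Lie algebra, the Harish-Chandra bimodules with given generalized infinitesimal characters form a version of the Hecke category \cite{BG}, \cite{BB}. An affine Lie algebra $\gk$ at noncritical level has no center with which to define such characters. Campbell and Dhillon \cite{CD} replaced the center by the action of the loop group $LG$ on the category $\gk\dmod$. They defined a block to be the subcategory generated under $LG$ by a Verma module. For integral weights at integral noncritical levels, they identified each block with a category of Whittaker D-modules \cite[Theorem 1.5.2]{CD}, and deduced a description of the bimodules as bi-Whittaker sheaves \cite[Theorem 1.4.2]{CD}.

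\subsection{} These theorems have two restrictions. The first is integrality. The second is that Verma modules only generate tamely ramified categories, so that nothing is said about modules of positive depth. We remove both restrictions, and show that no further blocks remain to be found.

\subsection{Infinitesimal characters}

\subsubsection{} Let $G$ be almost simple and simply connected, and let $\kappa$ be any level other than the critical level $\kappa_c$. Our infinitesimal characters are the \emph{formal types} $\chi=(X,\xi)$. These are the normal forms
\[
d+(X+\xi)\,dz/z
\]
of $G$-connections on the punctured disk with semisimple formal monodromy. Here $X$ is a polynomial in negative, possibly fractional, powers of $z$, and the residue $\xi$ is taken modulo the affine Weyl group of the centralizer of $X$. Section \ref{s:types} gives an algebraic definition, and connections play no further role. For $X=0$ a formal type is an arbitrary dot orbit of weights.

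\subsubsection{} To $\chi$ we attach a compact open subgroup $J\subset LG$ and a character $\theta$ of its Lie algebra. We let
\[
\gk\dmod_\chi\subset\gk\dmod
\]
be the subcategory generated under $LG$ by the module induced from $\theta$. It depends only on $\chi$. For $X=0$, the group $J$ is an Iwahori subgroup and the module is a Verma module.

Put $\kappa^\vee=-\kappa+2\kappa_c$, and let $\kappa_\circ$ be a noncritical level such that $\kappa_\circ-\kappa$ is integral. This condition is needed for $LG$ to act diagonally. As in \cite{CD}, though with different signs in the labels, we set
\[
\HCh_{\chi,\phi}:=\big(\widehat{\fg}_{\kappa^\vee}\dmod_\chi\otimes\widehat{\fg}_{\kappa_\circ}\dmod_\phi\big)^{LG}.
\]

\subsection{Equivalences with Hecke categories}

\subsubsection{} For a suitable choice of $J$, the formal type $\chi$ also gives an additive character $\psi$ of the prounipotent radical $\mathring J$, a Steinberg condition $\st$ on $(\mathring J,\psi)$-equivariant objects, and a finite group $\Omega$. The group $\Omega$ is trivial if $X$ involves only integral powers of $z$, and in particular if $X=0$. Write $\mathring J_\circ,\psi_\circ,\Omega_\circ$ for the data attached to $\phi$ at level $\kappa_\circ$.

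\begin{theo}\label{t:hch}
For all noncritical levels $\kappa,\kappa_\circ$ with integral difference, and all formal types $\chi,\phi$, there are equivalences
\[
\HCh_{\chi,\phi}\simeq D_\kappa\big((\mathring J,\psi,\st)\backslash LG/(\mathring J_\circ,\psi_\circ,\st)\big)^{\Omega\times\Omega_\circ}\simeq\big(\widehat{\fg}_{\kappa_\circ}\dmod_\phi^{\mathring J,\psi,\st}\big)^{\Omega}.
\]
\end{theo}

The equivalences respect composition of bimodules, see Section \ref{s:bimod}. As in \cite{CD}, they come from a localization theorem.

\begin{theo}\label{t:loc}
For every noncritical level $\kappa$ and every formal type $\chi$, there is a $D_\kappa(LG)$-equivariant equivalence
\[
\gk\dmod_\chi\simeq D_\kappa(LG/\mathring J,\psi,\st)^\Omega.
\]
\end{theo}

For $X=0$ and integral levels and weights, these are the two theorems of \cite{CD}. The next result says that our list of blocks is complete.

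\begin{theo}\label{t:blocks}
The subcategories $\gk\dmod_\chi$ are pairwise orthogonal, and their inclusions have continuous right adjoints $i^!_\chi$. If $Q\in\gk\dmod$ is nonzero, then $i_\chi^!Q\neq0$ for some $\chi$ defined over an extension of the ground field. Likewise, every nonzero affine Harish-Chandra bimodule has a nonzero projection to some $\HCh_{\chi,\phi}$.
\end{theo}

As in finite type, the direct sum of the blocks is a proper subcategory. We do not describe how the whole category is glued from them.

\begin{ex}
Let $X$ be regular with a single term of order $1/h$, where $h$ is the Coxeter number. Then $J=\mathring I$ is the radical of an Iwahori subgroup, $\psi$ is nontrivial on every affine simple root subgroup, and $\Omega$ is the center $Z$ of $G$. Theorem \ref{t:loc} says that the universal nondegenerate Whittaker module generates a copy of $D_\kappa(LG/Z\mathring I,\psi)$. Since $Z$ acts trivially on $\gk\dmod$ but not on $D_\kappa(LG/\mathring I,\psi)$, the group $\Omega$ cannot be omitted.
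\end{ex}

\begin{re}
Theorem \ref{t:loc} is false at the critical level, already for $X=0$. There a Verma module is a compact Iwahori-equivariant object with infinite dimensional endomorphism algebra \cite[Chapter 9]{Fr}. Compact Iwahori-equivariant objects of $D_\kappa(LG/\mathring I,\psi,\st)$ are holonomic, and so have finite dimensional endomorphisms. For localization at the critical level, which takes another form, see \cite{RY}.
\end{re}

\subsection{The method, and earlier work}

\subsubsection{} We keep the plan of \cite{CD}: a block is induced from a maximally singular category attached to a finite dimensional group, and the latter is a Steinberg module. Section \ref{s:locI} is their argument for the second step, with a Weyl algebra added.

Their proof of the first step uses the properness of the affine flag variety and the generation of its Hecke category by simple reflections. We need substitutes for both. The space $LG/J$ is not ind-proper, but we show that it behaves as if it were on objects transforming by $X$. We then compute the homomorphisms between induced modules directly. A filtration degenerates $\gk$ to the semidirect product of a twisted affine algebra and a Heisenberg algebra, and the induced module to the product of a simple Verma module and a Fock module.

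\subsubsection{} For regular weights at negative level, integral or not, localization goes back to Kashiwara--Tanisaki \cite{KT}; see \cite{DR} for a categorical treatment. Nonintegral weights are anticipated, for the linkage principle, in \cite[Section 8.1]{CD}. The Hecke categories that arise for $X=0$ and regular weights are studied in \cite{DLYZ}. To our knowledge, no localization theorem for wildly ramified blocks at noncritical level has been published.

Several of our tools are borrowed. The groups $J$ and the intertwining Lemma \ref{l:inter} are modeled on the work of Adler and Yu on $p$-adic groups \cite{Ad}, \cite{Yu}; such groups appear in the geometric setting in \cite{NY}. The proof of completeness follows the pattern of Moy--Prasad, Kim and Fintzen \cite{MP}, \cite{Kim}, \cite{Fi}, and its first step is Yang's categorical Moy--Prasad theory \cite{Ya}. Modules attached to unramified irregular types were studied in \cite{FFT}, \cite{FR}. Our filtration is a variant of the Kazhdan filtration \cite{GG}, and the last step of Section \ref{s:homs} is Voronov's vanishing argument \cite{Vo}.

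\subsection{Organization of the paper} Section \ref{s:prelim} fixes notation, and Section \ref{s:types} defines formal types and their modules. Section \ref{s:proper} contains the categorical tools. Section \ref{s:locI} treats the finite dimensional case, and Section \ref{s:homs} the cohomology calculation. Theorem \ref{t:loc} is proved in Section \ref{s:locII}, Theorem \ref{t:blocks} for modules in Section \ref{s:link}, and the statements on bimodules in Section \ref{s:bimod}.

\section{Preliminaries and notation}\label{s:prelim}

We use the foundations reviewed in \cite[Section 2]{CD}, for which see also \cite{Be} and \cite{Ra}.

\subsection{Categorical representations}

\subsubsection{} The ground field $k$ is algebraically closed of characteristic zero. A \emph{point} of an ind-scheme has values in an algebraically closed extension of $k$, and we extend scalars without comment. Categories are cocomplete dg-categories, and $\Hom$ denotes the complex of maps. A D-module on an ind-scheme of ind-finite type vanishes if its $!$-fibres at all points vanish.

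We write $LG=G(\!(z)\!)$ and $L\fg=\fg(\!(z)\!)$. Let $\kappa_b$ be the basic form, let $\kappa_c$ be $-\frac12$ times the Killing form, and write
\[
\kappa-\kappa_c=c\,\kappa_b,\qquad c\in k^\times.
\]

\subsubsection{}\label{sss:ind} For $\Gamma\subset LG$, a \emph{$\Gamma$-category} is a module for the category $D_\kappa(\Gamma)$ of twisted D-modules. A continuous adjoint of an equivariant functor is equivariant. For a compact open subgroup $K\subset\Gamma$ put $\Ind_K^\Gamma=D_\kappa(\Gamma)\otimes_{D_\kappa(K)}-$. This operation preserves adjunctions.

The insertion $\sS\to\Ind_K^\Gamma\sS$ is fully faithful with continuous right adjoint, and its image is orthogonal to its translates by points outside $K$. If $\Gamma/K$ is ind-proper and $\sC$ is a $\Gamma$-category, the action functor $\Ind_K^\Gamma\sC\to\sC$ has a continuous right adjoint.

\subsubsection{}\label{sss:fourier} Let $J$ be a compact open subgroup which is an extension of a torus by a prounipotent group. By a \emph{character} of $J$ we mean a continuous character $\theta$ of the preimage $\widehat\fj\subset\gk$ of its Lie algebra, with $\theta(\one)=1$. It defines a $J$-category $\Vect_\theta$. We put
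\[
\sC^{J,\theta}=\Hom_J(\Vect_\theta,\sC),\qquad D_\kappa(\Gamma/J,\theta)=\Ind_J^\Gamma\Vect_\theta .
\]
The forgetful functor $\sC^{J,\theta}\to\sC$ has a continuous right adjoint $\Av^{J,\theta}$. If $J$ is prounipotent, the central extension splits canonically over it, the forgetful functor is fully faithful, and distinct characters give orthogonal subcategories.

Let $A\subset A'$ be prounipotent with $A'/A$ a vector group, and let $\theta$ be a character of $A'$. Let $\cE$ be the affine space of characters of $A'$ which agree with $\theta$ on $A$. By Fourier transform, $\sC^{A,\theta}$ is a module for $(D(\cE),\otimes^!)$, with fibre $\sC^{A',\theta'}$ at $\theta'$. A nonzero object has a nonzero fibre at some point of $\cE$.

\subsection{Lie algebra representations}

\subsubsection{} The renormalized derived category $\gk\dmod$ is an $LG$-category. Modules induced from finite dimensional smooth modules of compact open subalgebras are compact, and maps between them are computed by continuous Lie algebra cohomology. Restriction, and induction from a compact open subalgebra, are equivariant \cite[Section 2.5]{CD}.

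Semi-infinite cohomology identifies the dual of $\gk\dmod$ with $\widehat\fg_{\kappa^\vee}\dmod$, equivariantly \cite{AG}, \cite{Ra}. We write $\mathbf D$ for the resulting anti-equivalence on compact objects.

\section{Formal types and standard modules}\label{s:types}

\subsection{Irregular classes}

\subsubsection{} Fix a compatible system of roots of unity, and write $\ee(d)$ for $\exp(2\pi id)$ when $d$ is a rational number or a rational cocharacter. Let $H\subset G$ be a maximal torus. An \emph{irregular class} is a Weyl group orbit of finite sums
\[
X=\sum_{d\in\QQ_{>0}}X_dz^{-d},\qquad X_d\in\fh,
\]
which is stable under the substitution $z^d\mapsto\ee(d)z^d$. Let $M\subset G$ be the Levi subgroup centralizing all the $X_d$.

A \emph{presentation} of the class consists of $H$, a representative $X$, and an element $\tau\in G$ of finite order. We require that $\Ad(\tau)X_d=\ee(-d)X_d$ for all $d$, and that $\tau$ normalizes $H$ and a Borel subgroup of $M$ containing $H$. One exists with $\tau$ in Tits' finite group of lifts of the Weyl group. If all the exponents $d$ are integers, one may take $\tau=1$. Put $T=(H^\tau)^\circ$. By \cite{St}, this is a maximal torus of $M^\tau$ with centralizer $H$ in $M$, and every maximal torus of $M^\tau$ arises from a $\tau$-stable Borel pair in this way.

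\subsubsection{} Write $\tau=\ee(x)$, with $x$ a rational cocharacter commuting with $T$, and let $\fg_d$ be the $\ee(d)$-eigenspace of $\tau$. Conjugation by $z^x$ identifies $LG$ with the $\tau$-twisted loop group. It identifies $\gk$ with the completion of $\bigoplus_d\fg_dz^d\oplus k\one$, with the bracket
\[
[az^d,bz^{d'}]=[a,b]z^{d+d'}+d\,\delta_{d,-d'}\,\kappa(a,b)\one .
\]
We use these coordinates from now on. Another choice of $x$ changes them by an element of $LG$. We write $LM$, $L\fm$, and so on, for the twisted loops with values in a $\tau$-stable subgroup or subspace. For $a,b\in L\fg$, let $\langle a,b\rangle$ be the constant term of $(\kappa-\kappa_c)(a,b)$. We also write $X$ for the functional $\langle X,-\rangle$.

\subsubsection{}\label{sss:recenter} For $\mu\in X_*(T)_\QQ$, conjugation by $z^\mu$ replaces $\tau$ by $\ee(\mu)\tau$. Call this \emph{recentering}. Any two presentations of a class are related by $G$-conjugation and recentering. Indeed, after conjugating, they have the same $H$, the same $X$, and the same stable Borel subgroup of $M$. Then $\tau'\tau^{-1}\in H$. As $H=T\cdot(1-\tau)H$, a further conjugation by $H$ makes $\tau'\tau^{-1}$ a torsion point of $T$. All our constructions are compatible with these two operations, so we may fix one presentation for each class.

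\subsubsection{} Let $\cN\subset LM$ be the subgroup of elements $\dot w=nz^\mu$ with $n\in N_M(H)$ and $\mu\in X_*(T)_\QQ$. The quotient $\tW=\cN/T$ is the Iwahori--Weyl group of $LM$. It acts on $\ft$ and on $\cA=X_*(T)_\RR$ by the same rational affine formula $y\mapsto n(y-\mu)$. It contains the translations by $X_*(T)$, and point stabilizers are finite. For Iwahori subgroups $I,I'$ of $LM$ attached to alcoves of $\cA$, one has the Bruhat decomposition $LM=I\cN I'$ on points \cite{HR}.

\begin{defn}
A \emph{formal type} $\chi=(X,\xi)$ is an irregular class together with an orbit $\tW\xi\subset\ft$.
\end{defn}

\subsection{Admissible subalgebras}

\subsubsection{} For a root $\alpha$ of $H$ outside $M$, let $r_\alpha>0$ be the order of the pole of $\alpha(X)$. Put $\fg^{(0)}=\fm$, and for $r>0$ let $\fg^{(r)}$ be the sum of the root spaces with $r_\alpha=r$. Put $\fe=\bigoplus_{r>0}\fg^{(r)}$. The spaces $\fg^{(r)}$ are mutually orthogonal and are stable under $M$ and $\tau$. Since the order of a pole is ultrametric,
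\begin{equation}\label{e:ultra}
\text{if $[\fg^{(r_1)},\fg^{(r_2)}]$ has a component in $\fg^{(r_3)}$, then $\max(r_1,r_2,r_3)$ is attained at least twice.}
\end{equation}

Call $a=a_0z^d\in L\fg$ \emph{homogeneous} if $a_0$ lies in some $\fg^{(r)}$ and has some $T$-weight $\beta$. A subspace is \emph{graded} if it is the closed span of homogeneous elements. For $y\in\cA$ put
\[
|a|_y=d+\beta(y),\qquad \deg_y a=|a|_y-r/2 .
\]
The first is the Moy--Prasad degree. It defines a parahoric subgroup $P_y=G_y\ltimes P_y^+$ of $LG$, where $G_y$ is reductive with Lie algebra the part with $|a|_y=0$.

\begin{lem}\label{l:deg}
Let $a,b\in L\fg$ be homogeneous, and put $q=\deg_ya+\deg_yb$.
\begin{enumerate}
\item The components of $[a,b]\in L\fg$ have degree $q$ if $a$ or $b$ lies in $L\fm$, and degree $>q$ otherwise.
\item $\langle X,[a,b]\rangle=0$ unless $a,b\in L\fg^{(r)}$ for some $r>0$, and $q\leqslant0$. For $q=0$ it equals
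\[
\omega(a,b):=\langle X_rz^{-r},[a,b]\rangle.
\]
The form $\omega$ on $L\fe$ is $L\fm$-invariant, and pairs opposite degrees perfectly.
\item The central term of the bracket in $\gk$ vanishes unless $a,b\in L\fg^{(r)}$ and $q=-r$.
\end{enumerate}
\end{lem}

\begin{proof}
A component in $L\fg^{(r_3)}$ has degree $q+(r_1+r_2-r_3)/2$, so (1) follows from \eqref{e:ultra}. For (2), the operator $\on{ad}X_d$ preserves $\fg^{(r)}$, kills it for $d>r$, and is invertible on it for $d=r>0$. The term $X_dz^{-d}$ contributes only when $q=d-r$. Part (3) is clear.
\end{proof}

\subsubsection{} Let $\fk_y$ and $\fk_y^+$ be the parts of $L\fg$ with $\deg_y\geqslant0$ and $\deg_y>0$. Then
\[
\fk_y=\fm_y\oplus\fv_y\oplus\fk_y^+,
\]
where $\fm_y$ and $\fv_y$ are the degree zero parts of $L\fm$ and $L\fe$. By the lemma, $\fk_y$ is a subalgebra, $X$ is an invariant character of the ideal $\fk_y^+$, and $\fv_y$ is a symplectic representation of $\fm_y$. Put
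\[
M_y=G_y\cap LM,\qquad K^+=\exp\fk_y^+,\qquad U=\exp(\fv_y\oplus\fk_y^+),\qquad K=M_y\ltimes U.
\]
The group $M_y$ is reductive, possibly disconnected, with maximal torus $T$.

An element of $\cN$ lies in $P_y$ if and only if it fixes $y$, and it then lies in $G_y$. An element of $M_y$ normalizing $T$ normalizes $H$ and preserves $|\cdot|_y$, so it lies in $\cN$. Thus, writing $K^\circ$ for the identity component,
\begin{equation}\label{e:stab}
\cN\cap K=N_{M_y}(T)=\cN_y:=\on{Stab}_\cN(y),\qquad K=K^\circ\cN_y .
\end{equation}

\begin{defn}
A subalgebra is \emph{admissible at $y$} if it has the form $\fj=\fb\oplus\Lambda_0\oplus\fk_y^+$, where $\fb\supset\ft$ is a Borel subalgebra of $\fm_y$ and $\Lambda_0\subset\fv_y$ is a graded $\fb$-stable Lagrangian.
\end{defn}

Such subalgebras exist by Borel's fixed point theorem. Put $\fj^+=\Lambda_0\oplus\fk_y^+$, and write $\fj=\ft\oplus\mathring\fj$ with $\mathring\fj$ pronilpotent. Let $J^+\subset\mathring J\subset J$ be the corresponding connected groups. We have $\fj=\fri\oplus\Lambda$, where $\fri$ is an Iwahori subalgebra of $L\fm$. The lattice $\Lambda\subset L\fe$ is Lagrangian both for $\omega$ and for $\langle X,[-,-]\rangle$, by Lemma \ref{l:deg}(2).

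The canonical splittings of the central extension over $\mathring J$ and $P_y^+$ are the evident ones in our coordinates, since they commute with $T$ and loop rotation.

\subsection{Standard modules}

\subsubsection{} Let $\fa$ be a graded lattice in $L\fg$, $L\fm$ or $L\fe$, and let $\partial$ be the loop degree operator. For an operator $B$ on $\fa$ which agrees with a polynomial loop in large degrees, let $\tr^{\rm reg}B$ be the constant term at $\epsilon=0$ of $\tr(e^{-\epsilon\partial}B)$. This makes sense over $k$, as the trace is a rational function of a root of $e^{-\epsilon}$. Define $\rho(\fa)\in\ft^*$ by
\[
\rho(\fa)(t)=\tfrac12\tr^{\rm reg}(\on{ad}t\mid\fa).
\]
Changing the lattice changes $\rho$ by half of the relative trace. For $\fa\subset L\fg$, expanding $e^{-\epsilon\beta(\mu)}/\epsilon$ gives $\rho(\Ad(z^\mu)\fa)=\rho(\fa)+\kappa_c(\mu,-)$. On the other hand, $z^\mu$ changes weights of level $\kappa$ by $-\kappa(\mu,-)$. Therefore
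\begin{equation}\label{e:rho}
\dot w\in\cN\ \text{ carries the level $\kappa$ weight }\ \langle\xi,-\rangle-\rho(\fa)\ \text{ to }\ \langle w\xi,-\rangle-\rho(\dot w\fa).
\end{equation}

\begin{defn}
For $\fj$ admissible and $\xi\in\ft$, put $\theta=\langle X+\xi,-\rangle-\rho(\fj)$, where $\rho(\fj)$ is extended by zero on $\mathring\fj$. This is a character of $J$ by Lemma \ref{l:deg}. The \emph{standard module} is
\[
\VV_{\fj,\xi}=U(\gk)\otimes_{U(\widehat\fj)}k_\theta ,
\]
and $\gk\dmod_\chi$ is the $LG$-subcategory which it generates.
\end{defn}

The module $\VV_{\fj,\xi}$ is compact and $(J,\theta)$-equivariant. We show in Corollary \ref{c:indep} that the subcategory depends only on $\chi$.

\begin{lem}\label{l:dual}
We have $\dot w\VV_{\fj,\xi}\simeq\VV_{\dot w\fj,w\xi}$ for $\dot w\in\cN$. Up to a shift, $\mathbf D\VV_{\fj,\xi}$ is the standard module with the same $X$, $\fj$ and $\xi$ at level $\kappa^\vee$.
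\end{lem}

\begin{proof}
The first claim is \eqref{e:rho}. By Shapiro's lemma for semi-infinite cohomology, $\mathbf D\VV_{\fj,\xi}$ is a shift of the module induced from the character $\theta^\vee$ such that $\theta+\theta^\vee$ kills the canonical splitting over $\fj$ of the Tate extension $\widehat\fg_{2\kappa_c}$.

That splitting is $a\mapsto a+2\rho(\fj)(a)\one$. Indeed, on $\mathring\fj$ it comes from the group. On $\ft$ the formula holds for the lattice $\Ad(z^x)\fg[\![z]\!]$, and both sides change by the relative trace when the lattice changes. So $\theta^\vee=-\langle X+\xi,-\rangle-\rho(\fj)$, and $\kappa^\vee-\kappa_c=-(\kappa-\kappa_c)$.
\end{proof}

\section{Intertwining and properness}\label{s:proper}

In this section we show that $J$, with its character, has two properties of an Iwahori subgroup: it has discretely many relevant double cosets, and convolution from it preserves compact objects.

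\subsection{Intertwining}

\begin{lem}\label{l:inter}
Let $\fj,\fj'$ be admissible for $X,X'$ respectively. Let $g$ be a point of $LG$ such that $X$ and $\Ad(g)X'$ define the same character of $J^+\cap gJ'^+g^{-1}$. Then $X$ and $X'$ have the same irregular class. If they have the same presentation, then $g\in J^+\cdot LM\cdot J'^+\subset J\cN J'$.
\end{lem}

\begin{proof}
Let $\fj$ be admissible at $y$, and let $L\fm_{\geqslant0}$ be the part of $L\fm$ with $|a|_y\geqslant0$. The operator $\on{ad}X$ is bijective on $L\fe$, and lowers $|\cdot|_y$ by exactly $r$ on $L\fg^{(r)}$. Since $\Lambda$ is Lagrangian,
\[
(\fj^+)^\perp=L\fm_{\geqslant0}\oplus[X,\Lambda].
\]
In particular, the $\fg^{(r)}$-components of this space have $|\cdot|_y\geqslant-r/2$.

We claim that every $Z\in X+(\fj^+)^\perp$ is $J^+$-conjugate to an element of $X+L\fm_{\geqslant0}$. Write $Z=X+Y+[X,b]$ with $Y\in L\fm_{\geqslant0}$, $b\in\Lambda$ and $\deg_yb\geqslant q\geqslant0$. Then
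\[
\Ad(e^b)Z=X+Y+[b,Z']\qquad\text{for some }Z'\in(\fj^+)^\perp.
\]
Suppose components of $b$ and $Z'$ in $L\fg^{(r_1)}$ and $L\fg^{(r_2)}$ contribute to $L\fg^{(r_3)}$, with $r_3>0$. By \eqref{e:ultra} the contribution has
\[
|\cdot|_y\geqslant q+\frac{r_1-r_2}2\geqslant q-\frac{r_3}2+\frac{\min(r_1,r_3)}2 .
\]
So $\Ad(e^b)Z$ has the same form as $Z$, with $q$ increased by at least $\frac12\min_\alpha r_\alpha$. The iteration converges in $J^+$, which proves the claim.

By hypothesis, $X+(\fj^+)^\perp$ meets $\Ad(g)(X'+(\fj'^+)^\perp)$. By the claim, after multiplying $g$ by $J^+$ on the left and $J'^+$ on the right, we have $\Ad(g)(X'+Y')=X+Y$. Here $Y$ commutes with $X$ and has integral eigenvalues, and likewise for $Y'$.

Now $X$ is determined by $X+Y$: on the generalized eigenspace of $\on{ad}(X+Y)$ for a Puiseux series $\zeta$, the operator $\on{ad}X$ is the polar part of $\zeta$. Hence $\Ad(g)X'=X$. If the presentations agree, this says that $g\in LM$, and we conclude by the Bruhat decomposition.
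\end{proof}

By Section \ref{sss:fourier} it follows that, in any $LG$-category, $\Hom(gv',v)=0$ for $(J^+,X)$-equivariant $v$ and $(J'^+,X')$-equivariant $v'$, unless $g$ is as in the conclusion of the lemma.

\subsection{Properness}

\begin{lem}\label{l:mackey}
Let $A\subset A'$ and $\cE$ be as in Section \ref{sss:fourier}, for a character $X$ of $A'$. Suppose $A$ and $A'$ are normal in a compact open subgroup $C$ which fixes $X|_A$. If the $C$-orbit of $X$ in $\cE$ is closed, with stabilizer $C'$, then for any $C$-category $\sC$ the functor $\Ind_{C'}^C\sC^{A',X}\to\sC^{A,X}$ has a continuous right adjoint.
\end{lem}

\begin{proof}
The action of $D(\cE)$ on $\sC^{A,X}$ is compatible with $C$. A $C$-equivariant category over $C/C'$ is induced from its fibre. So our functor is the inclusion of the objects supported on the orbit, and its right adjoint is $!$-restriction.
\end{proof}

\subsubsection{}\label{sss:chain} We interpolate between $P_y$ and $K$. For $s\geqslant0$, let $\fa_s$ and $\fu_s$ be the closed spans of the homogeneous $a\in L\fg^{(r)}$, for all $r$, such that
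\[
\fa_s:\ |a|_y>\max(s,r/2),\qquad\qquad\fu_s:\ |a|_y>0\ \text{ and }\ |a|_y\geqslant\min(r-s,r/2).
\]
Both are subalgebras by \eqref{e:ultra}. Let $A_s\subset U_s$ be their groups. Let $Z_s\subset G_y$ be the centralizer of the $X_dz^{-d}$ with $d>s$, and put $C_s=Z_s\ltimes U_s$. For large $s$ we have $C_s=P_y$, while $C_0=K$ and $A_0=K^+$. These groups jump at a discrete set of $s$. A subscript $s-$ denotes the value at $s-\epsilon$ for small $\epsilon>0$.

For $s>0$ we have
\begin{equation}\label{e:chain}
[\fu_s,\fa_{s-}]\subset\fa_s,\qquad\langle X,[\fu_s,\fa_s]\rangle=0 .
\end{equation}
To see the first, take $b\in\fu_s\cap L\fg^{(r_1)}$ and $a\in\fa_{s-}\cap L\fg^{(r_2)}$. A component of $[b,a]$ in $L\fg^{(r_3)}$ has $|\cdot|_y>s$. If $r_3\leqslant r_2$, it clearly has $|\cdot|_y>r_3/2$. Otherwise $r_3=r_1>0$, and $|\cdot|_y\geqslant\min(r_1-s,r_1/2)+s>r_3/2$. The second holds because $\max(s,r/2)+\min(r-s,r/2)=r$.

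Thus $X$ is a $C_s$-invariant character of $A_s$. The space $\cE_s$ of its extensions to $A_{s-}$ is $X+(\fa_{s-}/\fa_s)^*$, where
\[
\fa_{s-}/\fa_s=\bigoplus_{r<2s}\big\{a\in L\fg^{(r)}\text{ with }|a|_y=s\big\}.
\]
By \eqref{e:chain}, $\exp(b)\in U_s$ acts on $\cE_s$ as the translation by $\langle[b,X],-\rangle$. This only involves the components of $b$ with $s<r<2s$ and $|b|_y=r-s$. By Lemma \ref{l:deg}(2), the translations so obtained are exactly the duals of the summands with $s<r<2s$, and the kernel of the action is $U_{s-}$.

\begin{pro}\label{p:proper}
Let $\Gamma$ be $K^\circ$ or $LG$, and let $\sC$ be a $\Gamma$-category. The functor $\Ind_J^\Gamma\sC^{J^+,X}\to\sC$ has a continuous right adjoint.
\end{pro}

\begin{proof}
We factor it into functors with continuous right adjoints. Suppose first that $\Gamma=LG$. For large $s$, the functor $\Ind_{C_s}^{LG}\sC^{A_s,X}\to\sC$ is of this kind, since $LG/P_y$ is ind-proper.

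Now let $s>0$. Modulo the translations just described, the $C_s$-orbit of $X$ in $\cE_s$ is the $Z_s$-orbit of $X_sz^{-s}$. This is a semisimple element in a graded piece of the reductive Lie algebra $\bigoplus_{r\leqslant s}\fg^{(r)}$, whose degree zero piece is the Lie algebra of $Z_s$. Its orbit is therefore closed \cite{Vi}: it is open and closed in the intersection of its conjugacy class with the graded piece. The stabilizer of $X$ is $C_{s-}$. So Lemma \ref{l:mackey} applies to
\[
\Ind_{C_{s-}}^{C_s}\sC^{A_{s-},X}\to\sC^{A_s,X}.
\]
After finitely many steps we reach $\Ind_K^{LG}\sC^{K^+,X}$.

Let $B\subset M_y$ be the Borel subgroup with Lie algebra $\fb$. The quotient of $K$, or of $K^\circ$, by $B\ltimes U$ is proper. So in both cases it remains to treat $\Ind_J^{B\ltimes U}\sC^{J^+,X}\to\sC^{K^+,X}$. The group $U$ acts transitively on the extensions of $X$ from $K^+$ to $J^+$, and the stabilizer of $X$ in $B\ltimes U$ is $J$. Lemma \ref{l:mackey} applies once more.
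\end{proof}

\begin{cor}\label{c:crit}
Let $\Gamma$ and $\sC$ be as above. Let $v\in\sC^{J,\theta}$ be compact in $\sC$, and let $\langle v\rangle$ be the $\Gamma$-subcategory it generates.
\begin{enumerate}
\item The category $\langle v\rangle$ is generated by objects compact in $\sC$, so its inclusion has a continuous right adjoint $i^!$. We have $i^!Q=0$ if and only if $\Hom(gv,Q)=0$ for all points $g$ of $\Gamma$.
\item Let $\Phi:\langle v\rangle\to\sD$ be equivariant, with $\Phi v$ compact. Then $\Phi$ has a continuous right adjoint $\Phi^R$, and is fully faithful if the unit $v\to\Phi^R\Phi v$ is an isomorphism. This holds in particular if $\Phi$ is fully faithful on $(J,\theta)$-equivariant objects.
\end{enumerate}
\end{cor}

\begin{proof}
The $J$-equivariant functor $\Vect_\theta\to\sC^{J^+,X}$ defined by $v$ has a continuous right adjoint. By induction to $\Gamma$ and Proposition \ref{p:proper}, so does
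\[
\pi_v:D_\kappa(\Gamma/J,\theta)\to\sC .
\]
Its source is compactly generated, and its image generates $\langle v\rangle$ under colimits. The $!$-fibre of $\pi_v^RQ$ at $g$ is $\Hom(gv,Q)$. This proves (1).

For (2), the functor $\Phi\pi_v=\pi_{\Phi v}$ preserves compact objects, so $\Phi$ does. The unit is an equivariant natural transformation, so it is an isomorphism on $\langle v\rangle$ if it is one on $v$. Finally, the adjunction restricts to equivariant objects.
\end{proof}

\section{Localization I: the Steinberg module}\label{s:locI}

\subsection{A finite dimensional category}

\subsubsection{} Fix $y\in\cA$. Let $\cU$ be the quotient of $U(\widehat\fk_y)$ by the relations $\one=1$ and $a=\langle X,a\rangle$ for $a\in\fk_y^+$. Then $\cU\dmod$ is a $K$-category. Inflation followed by induction is a $K$-equivariant functor
\[
\on{ind}:\cU\dmod\to\gk\dmod .
\]
It preserves compact objects, and sends $V_{\fj,\xi}:=\cU\otimes_{U(\widehat\fj)}k_\theta$ to $\VV_{\fj,\xi}$ for $\fj$ admissible at $y$.

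Let $\mathbb W$ be the Weyl algebra of $\fv_y$. Subtracting from each element of $\fm_y$ its Weyl ordered quadratic Hamiltonian gives a $K$-equivariant isomorphism
\[
\cU\simeq U_\kappa(\fm_y)\otimes\mathbb W,\qquad U_\kappa(\fm_y):=U(\widehat\fm_y)/(\one-1).
\]
The group $U$ acts trivially on the first factor and by translations on the second. The extension $\widehat\fm_y$ splits, so the first factor is isomorphic to the enveloping algebra of a reductive Lie algebra.

The Hamiltonians of $\ft$ act on the vacuum vector of the Fock module $\cF_{\Lambda_0}$ by $-\frac12\tr(-\mid\Lambda_0)$. Hence
\[
V_{\fj,\xi}\simeq\Delta\otimes\cF_{\Lambda_0},
\]
where $\Delta$ is a Verma module whose infinitesimal character is the orbit of the weight
\begin{equation}\label{e:infchar}
\langle\xi,-\rangle-\rho(\fk_y^+)
\end{equation}
under the Weyl group of $M_y^\circ$. This does not depend on $\fb$ or $\Lambda_0$. Let $\sS_{y,\xi}\subset\cU\dmod$ be the $K^\circ$-stable subcategory of complexes on whose cohomology the center of $U_\kappa(\fm_y)$ acts with this generalized character.

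\begin{pro}\label{p:gen}
The object $V_{\fj,\xi}$ generates $\sS_{y,\xi}$ as a $K^\circ$-category.
\end{pro}

\begin{proof}
By Corollary \ref{c:crit}(1), it suffices to find, for each nonzero $Q\in\sS_{y,\xi}$, a point $g$ with $\Hom(gV_{\fj,\xi},Q)\neq0$.

The central reduction of $U_\kappa(\fm_y)$ at our infinitesimal character has a nonzero $\Hom$ to $Q$. By \cite{BB}, it is the derived global sections of the sheaf of twisted differential operators on $M_y^\circ/B$, for the twist at which delta modules give the translates of $\Delta$. This is true for every twist, dominant or not. So the right adjoint of global sections does not kill $Q$, and $\Hom_{U_\kappa(\fm_y)}(m\Delta,Q)\neq0$ for some point $m$ of $M_y^\circ$.

This is a complex of $\mathbb W$-modules, that is, of D-modules on an affine space, whose delta modules are the $U$-translates of $m\cF_{\Lambda_0}$. One of its fibres is nonzero. Thus $\Hom(umV_{\fj,\xi},Q)\neq0$ for some point $u$ of $U$.
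\end{proof}

\begin{cor}\label{c:indep}
The category $\gk\dmod_\chi$ is independent of $y$, of $\fj$, and of the choice of $\xi$ in its orbit.
\end{cor}

\begin{proof}
By the proposition it is generated by $\on{ind}(\sS_{y,\xi})$, so for fixed $y$ it does not depend on $\fj$. A subalgebra admissible at a point close enough to $y$ is admissible at $y$. So the category is a locally constant function of $y\in\cA$, hence constant. The last claim now follows from Lemma \ref{l:dual}.
\end{proof}

\subsection{The maximally singular case}

\subsubsection{}\label{sss:adapted} We now choose $y$ to suit $\xi$. Let $p:k\to\RR$ be a $\QQ$-linear map with $p(1)=1$, which is injective on the $\QQ$-span of $1$, $1/c$ and the coordinates of $\xi\in X_*(T)\otimes k$. We call $y=p(\xi)\in\cA$ \emph{adapted} to $\xi$. Since $\tW$ acts by rational affine maps,
\begin{equation}\label{e:adapted}
wy=y\iff w\xi=\xi\qquad\text{for }w\in\tW .
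\end{equation}

For the rest of this section $y$ is adapted and $\fj$ is admissible at $y$. Write $\sS=\sS_{y,\xi}$ and $V=V_{\fj,\xi}$. By \eqref{e:rho} and \eqref{e:adapted}, the group $\cN_y$ fixes the weight \eqref{e:infchar}. By \eqref{e:stab}, it follows that $\sS$ is stable under all of $K$, and that its infinitesimal character is maximally singular.

\begin{lem}\label{l:line}
We have $\sS^{J,\theta}\simeq\Vect$, with generator $V$.
\end{lem}

\begin{proof}
The category $\cU\dmod^{J,\theta}$ is compactly generated by the modules induced from $\theta+\mu$, for $\mu\in X^*(T)$. By maximal singularity, those with $\mu\neq0$ have another infinitesimal character. So $V$ generates $\sS^{J,\theta}$.

Let $\fn_B$ be the nilradical of $\fb$. The endomorphisms of $V$ are a weight space in $H^*(\fn_B\ltimes\Lambda_0,\Delta\otimes\cF_{\Lambda_0})$, namely the highest weight space of $H^*(\fn_B,\Delta)$. This is $k$.
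\end{proof}

\subsubsection{} Let $\psi$ be the sum of $X$ and a generic character of $\mathring\fj/\fj^+=\fn_B$. It is a character of $\mathring J$. Consider the $K^\circ$-category $\on{Wh}=D_\kappa(K^\circ/\mathring J,\psi)$.

By Lemma \ref{l:inter} and the Bruhat decomposition of $M_y^\circ$, an object of $\on{Wh}^{J,\theta}$ has zero fibres outside the double cosets $J\dot w\mathring J$, for $w$ in the Weyl group of $M_y^\circ$. If $w$ is not the longest element $w_0$, the stabilizer contains a simple root subgroup on which $\psi$ is nontrivial and $\theta$ is trivial, so the fibre vanishes there too. For $w_0$, the stabilizer is prounipotent and the two characters agree on it. Therefore
\[
\on{Wh}^{J,\theta}\simeq\Vect,\qquad\text{with generator }\ \delta=\Av^{J,\theta}(\dot w_0\delta_\psi),
\]
where $\delta_\psi$ is the delta module at the base point. The object $\delta$ is holonomic, so it is compact in $\on{Wh}$.

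\begin{defn}\label{d:st}
The \emph{Steinberg module} is the $K^\circ$-subcategory $\on{St}=\langle\delta\rangle$ of $\on{Wh}$. For an $LG$-category $\sC$, put
\[
D_\kappa(LG/\mathring J,\psi,\st)=\Ind_{K^\circ}^{LG}\on{St},\qquad\sC^{\mathring J,\psi,\st}=\Hom_{K^\circ}(\on{St},\sC).
\]
\end{defn}

By Corollary \ref{c:crit}(1), these are full subcategories of $D_\kappa(LG/\mathring J,\psi)$ and $\sC^{\mathring J,\psi}$. For $X=0$ and integral data, this is the definition of \cite[Section 7.1]{CD}.

\begin{theo}\label{t:st}
There is a $K^\circ$-equivariant equivalence $\on{St}\simeq\sS$.
\end{theo}

\begin{proof}
Let $Y=\cU\otimes_{U(\mathring\fj)}k_\psi$. It is the tensor product of a universal Whittaker module $Y_0$ for $U_\kappa(\fm_y)$ with $\cF_{\Lambda_0}$. Let $i^!$ be the right adjoint to the inclusion of $\sS$ in $\cU\dmod$. The $(\mathring J,\psi)$-equivariant object $i^!Y$ defines an equivariant functor $\Phi:\on{Wh}\to\sS$. By adjunction,
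\[
\Hom_{\sS^{J,\theta}}(V,\Phi\delta)\simeq\Hom_\cU(V,\dot w_0Y)\simeq\Hom_{U_\kappa(\fm_y)}(\Delta,\dot w_0Y_0)\otimes\Hom_{\mathbb W}(\cF_{\Lambda_0},\cF_{\dot w_0\Lambda_0}).
\]
The first factor is a shifted line, since $\dot w_0Y_0$ is free of rank one over $U(\fb)$. The second is a shifted line by a Koszul complex.

By Lemma \ref{l:line}, $\Phi\delta$ is thus a shift of $V$, and $\Phi$ is an equivalence on $(J,\theta)$-equivariant objects. So $\Phi$ is fully faithful on $\on{St}$ by Corollary \ref{c:crit}(2), and essentially surjective by Proposition \ref{p:gen}.
\end{proof}

\section{Homomorphisms between standard modules}\label{s:homs}

This section contains the main calculation, and is where noncriticality is essential.

\subsection{The cohomology of a standard module}

\subsubsection{} Let $y=p(\xi)$ be adapted, let $\fj=\fri\oplus\Lambda$ be admissible at $y$, and put $\VV=\VV_{\fj,\xi}$ and $\nu=\langle\xi,-\rangle$. Let $\fj'=\fri'\oplus\Lambda'$ be admissible at an arbitrary point of $\cA$. We let $a\in\mathring\fj'$ act on $\VV$ through
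\[
\tilde a:=a-\langle X,a\rangle\one .
\]

\begin{pro}\label{p:coh}
If $p(1/c)<0$, then $H^*(\mathring\fj',\VV)$ has total dimension one, and $\ft$ acts on it by $\nu-\rho(\fj')$.
\end{pro}

\begin{proof}
\emph{Step 1: degeneration.} Give $\gk$ the decreasing filtration in which $\tilde a$ has degree $\deg_ya$ and $\one$ has degree zero. By Lemma \ref{l:deg} this is a Lie algebra filtration. Its associated graded is the semidirect product of $\widehat\fm_\kappa$ with the Heisenberg algebra of $(L\fe,\omega)$, with their central elements identified.

The induced filtration on $\VV$ is exhaustive and lies in degrees $\leqslant0$. By PBW, $\on{gr}\VV$ is induced from the character $\nu-\rho(\fj)$ of $\fri\ltimes\Lambda$.

The continuous Chevalley complex $\bigwedge^\bullet(\mathring\fj')^*\otimes\VV$ inherits an exhaustive, $\ft$-stable filtration. In a homogeneous basis of $\mathring\fj'$, only finitely many vectors have degree below any given bound. So the degrees occurring in the complex form a discrete set which is bounded above, and the spectral sequence converges. Write $\fn,\fn'$ for the pronilpotent radicals of $\fri,\fri'$. It suffices to prove the assertion for $H^*(\fn'\ltimes\Lambda',\on{gr}\VV)$.

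\emph{Step 2: the Fock module.} Let $\cF_\Lambda$ be the Fock module of the Heisenberg algebra. Let $\pi$ be the projection of $L\fe$ onto $\Lambda$ along a graded Lagrangian complement. For $a\in L\fm$, let $q_0(a)$ be the normally ordered quadratic operator on $\cF_\Lambda$ implementing $\on{ad}a$. Wick's formula gives
\[
[q_0(a),q_0(b)]-q_0([a,b])=\tfrac12\tr\big([\pi a\pi,\pi b\pi]-\pi[a,b]\pi\big).
\]
If we put $q(a)=q_0(a)-\frac12\tr^{\rm reg}(\pi a\pi)$, the right side becomes $\frac12\tr^{\rm reg}[\pi a\pi,\pi b\pi]$. For $a=a_0z^d$ and $b=b_0z^{-d}$, this is the constant term of
\[
\tfrac12(e^{-\epsilon d}-1)\tr(e^{-\epsilon\partial}\,\pi b\pi a\pi),
\]
which is $-\frac d2\tr(a_0b_0\mid\fe)$.

Let $\kappa_c^M$ be $-\frac12$ times the Killing form of $\fm$. We have shown that $q$ is an action of level $\kappa_c-\kappa_c^M$, in which the vacuum has weight $-\rho(\Lambda)$. By PBW,
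\[
\on{gr}\VV\simeq N\otimes\cF_\Lambda,
\]
where $N$ is the Verma module for $\widehat\fm$ of level $c\kappa_b+\kappa_c^M$ and highest weight $\nu-\rho(\fri)$.

By a Koszul complex, $H^*(\Lambda',\cF_\Lambda)$ is a line, of weight
\[
-\rho(\Lambda)-\tr(-\mid\Lambda'/\Lambda\cap\Lambda')=-\rho(\Lambda').
\]
Here we used that $\Lambda/\Lambda\cap\Lambda'$ and $\Lambda'/\Lambda\cap\Lambda'$ are dual. The algebra $\fn'$ acts trivially on this line, as it has no zero weights for $T$ and loop rotation. By Hochschild--Serre, it remains to show that $H^*(\fn',N)$ is a line of weight $\nu-\rho(\fri')$.

\emph{Step 3: $N$ is simple.} The module $N$ is a tensor product. One factor is a Fock module for the loops in the center of $\fm$. It is simple, since $c\kappa_b$ is nondegenerate there. The other factors are Verma modules for possibly twisted affine algebras, one for each $\tau$-orbit of simple factors of $\fm$ \cite[Chapter 8]{Kac}.

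By Kac--Kazhdan \cite{KK}, a Verma module of highest weight $\lambda$ is simple if $2(\lambda+\widehat\rho,\alpha)\neq n(\alpha,\alpha)$ for all positive roots $\alpha$ and integers $n\geqslant1$. The weight $\rho(\fri)$ of level $-\kappa_c^M$ serves as $\widehat\rho$. Indeed, it transforms equivariantly with $\fri$, so each simple reflection subtracts from it the corresponding simple root. Thus $\lambda+\widehat\rho$ is the weight $\nu$ of level $c\kappa_b$.

The condition for imaginary roots holds since $c\neq0$. View a real root $\alpha$, with $T$-weight $\beta$ and loop degree $d$, as the affine function $\beta+d$. The value of $\lambda+\widehat\rho$ on its coroot is
\[
2c\,\alpha(\xi)/(\beta,\beta),
\]
where $(\beta,\beta)\in\QQ_{>0}$ is computed with $\kappa_b$. If this were a positive integer, then $\alpha(\xi)\in\QQ_{>0}\cdot c^{-1}$, and so $\alpha(y)=p(\alpha(\xi))<0$. But the roots of $\fri$ are nonnegative at $y$. Hence $N$ is simple.

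\emph{Step 4: vanishing.} The module $N$ is free over the opposite algebra $\fn^-$. Being simple, it is isomorphic to its contragredient, and so it is cofree over $\fn$. Write $\fn'=\fn'_+\oplus\fn'_-$, where $\fn'_+=\fn'\cap\fn$ and $\fn'_-=\fn'\cap\fn^-$, and let $\ell=\dim\fn'_-<\infty$. Consider the Hochschild--Serre spectral sequences for these two subalgebras,
\[
E_1^{i,j}=H^j\big(\fn'_\pm,\textstyle\bigwedge^i(\fn'/\fn'_\pm)^*\otimes N\big)\Longrightarrow H^{i+j}(\fn',N).
\]
For $\fn'_+$, the terms vanish unless $j=0$ and $i\leqslant\ell$. For $\fn'_-$, they vanish unless $j=\ell$. So $H^*(\fn',N)$ is concentrated in degree $\ell$.

The Chevalley complex has finite dimensional weight spaces for $T$ and loop rotation. Its Euler character is
\[
e^\lambda\prod_{\alpha\in\fn'}(1-e^{-\alpha})\prod_{\alpha\in\fn}(1-e^{-\alpha})^{-1}=(-1)^\ell\, e^{\lambda}\prod_{\alpha\in\fn'_-}e^{-\alpha},
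\]
where $\lambda=\nu-\rho(\fri)$. So the cohomology is a line. The $T$-weights of $\fn'_-$ add up to $\rho(\fri')-\rho(\fri)$, so its weight is $\nu-\rho(\fri')$.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{c:homs}
Let $\fj$ be admissible at an adapted point $y=p(\xi)$, and put $\VV=\VV_{\fj,\xi}$.
\begin{enumerate}
\item Let $\VV'=\VV_{\fj',\xi'}$ with $\xi'\neq\xi$. If $p(1/c)<0$ then $\Hom(\VV',\VV)=0$. If $p(1/c)>0$ then $\Hom(\VV,\VV')=0$.
\item If $\dot w\in\cN$ does not lie in $K$, then $\Hom(\dot w\VV,\VV)=0$.
\item The endomorphisms of $\VV$ in $\gk\dmod^{J,\theta}$ are $k$.
\end{enumerate}
\end{cor}

\begin{proof}
The torus acts semisimply on the Chevalley complex. So for any $\fj'$ and $\xi'$ we have
\[
\Hom(\VV_{\fj',\xi'},\VV)\simeq C^*(\mathring\fj',\VV)_{\langle\xi',-\rangle-\rho(\fj')}\otimes\textstyle\bigwedge^\bullet\ft^* .
\]
For $(\fj',\xi')=(\fj,\xi)$, the first factor is the algebra in (3). Thus (3) is equivalent to $\End(\VV)$ having total dimension $2^{\dim T}$. If $p(1/c)<0$, then (1) and (3) follow from Proposition \ref{p:coh}. If $p(1/c)>0$, apply $\mathbf D$. By Lemma \ref{l:dual}, this replaces $c$ by $-c$ and preserves $X$, $\xi$, $y$ and $\fj$, so we are reduced to the first case.

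In (2) we have $w\xi\neq\xi$, by \eqref{e:stab} and \eqref{e:adapted}. As $\Hom(\dot w\VV,\VV)=\Hom(\VV,\dot w^{-1}\VV)$, the claim follows from (1) and Lemma \ref{l:dual}, for either sign of $p(1/c)$.
\end{proof}

\section{Localization II: induction of the Steinberg module}\label{s:locII}

We keep the notation of Section \ref{sss:adapted}.

\subsection{Blocks are induced}

\begin{theo}\label{t:ind}
The functor $\on{ind}:\sS\to\gk\dmod$ induces an $LG$-equivariant equivalence
\[
\Phi:\Ind_K^{LG}\sS\xrightarrow{\ \sim\ }\gk\dmod_\chi .
\]
\end{theo}

\begin{proof}
By Lemma \ref{l:line} and Corollary \ref{c:homs}(3), the functor $\on{ind}:\sS\to\gk\dmod$ is fully faithful on $(J,\theta)$-equivariant objects. By Proposition \ref{p:gen} and Corollary \ref{c:crit}(2) for $K^\circ$, it is fully faithful.

Let $v$ be the image of $V$ in $\Ind_K^{LG}\sS$. It is a compact, $(J,\theta)$-equivariant generator, and $\Phi v=\VV$ is compact. So $\Phi$ has a continuous right adjoint. Let $Q$ be the cone of the unit $v\to\Phi^R\Phi v$. By Corollary \ref{c:crit}, $\Phi$ is fully faithful if $\Hom(gv,Q)=0$ for all points $g$ of $LG$.

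Both $v$ and $Q$ are $(J,\theta)$-equivariant. By Lemma \ref{l:inter}, it is therefore enough to take $g=\dot w\in\cN$. In this case $\Hom(\dot wv,Q)$ is the cone of
\[
\Hom(\dot wv,v)\to\Hom(\dot w\VV,\VV).
\]
If $\dot w\in K$, this map is an isomorphism by the first paragraph. If $\dot w\notin K$, the source vanishes by Section \ref{sss:ind}, and the target vanishes by Corollary \ref{c:homs}(2).

Thus $\Phi$ is fully faithful. Its image is the subcategory generated by $\VV$.
\end{proof}

\subsection{The proof of Theorem \ref{t:loc}}

\subsubsection{} Put $\Omega=K/K^\circ$. By \eqref{e:stab} and \eqref{e:adapted}, it is the quotient of the stabilizer of $\xi$ in $\tW$ by the Weyl group of $M_y^\circ$. Since $\sS$ is a $K$-category, we have $\Ind_{K^\circ}^K\sS\simeq D(\Omega)\otimes\sS$. Right translation on the first factor gives an action of $\Omega$ which commutes with $K$. Its invariants, and equally its coinvariants, are $\sS$.

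Induce to $LG$, and transport the action through Theorem \ref{t:st}. We obtain an action of $\Omega$ on $D_\kappa(LG/\mathring J,\psi,\st)$ by equivariant autoequivalences, and
\[
\gk\dmod_\chi\simeq\Ind_K^{LG}\sS\simeq\big(\Ind_{K^\circ}^{LG}\sS\big)^\Omega\simeq D_\kappa(LG/\mathring J,\psi,\st)^\Omega .
\]
This proves Theorem \ref{t:loc}.

\subsubsection{} Suppose that $X$ has integral exponents, and take $\tau=1$. Then $\tW=W_M\ltimes X_*(H)$. The translation part of an element fixing $y$ lies in the real span of the coroots of $M$. As $G$ is simply connected, it lies in their integral span. So the stabilizer of $y$ is contained in the affine Weyl group of $M$, and is generated by reflections. Hence $\Omega$ is trivial, as claimed in the introduction.

\section{The linkage principle and exhaustion}\label{s:link}

In this section we prove Theorem \ref{t:blocks} for modules. The adjoints $i_\chi^!$ exist by Corollary \ref{c:crit}(1).

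\subsection{Linkage}

\begin{pro}\label{p:link}
If $\chi\neq\chi'$, then $i^!_{\chi'}$ vanishes on $\gk\dmod_\chi$.
\end{pro}

\begin{proof}
As $i^!_{\chi'}$ is equivariant, it suffices to show that $\Hom(g\VV',\VV)=0$ for all points $g$, for one choice of standard modules $\VV$ and $\VV'$ of types $\chi$ and $\chi'$. By Lemma \ref{l:inter}, we may assume that the irregular classes agree and that $g\in\cN$. Then $\xi$ and $\xi'$ lie in different $\tW$-orbits.

Choose $p$ to serve for both $\xi$ and $\xi'$. If $p(1/c)<0$, define $\VV$ at the point $p(\xi)$. Otherwise, define $\VV'$ at the point $p(\xi')$. In both cases Corollary \ref{c:homs}(1) gives the vanishing.
\end{proof}

\subsection{Exhaustion}

\begin{pro}\label{p:exhaust}
Let $Q$ be a nonzero object of an $LG$-category. After extending scalars, there are $X$, $y$ and $g\in LG$ with $\Av^{K^+,X}(gQ)\neq0$.
\end{pro}

\begin{proof}
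We use the groups of Section \ref{sss:chain}. Say that $Q$ \emph{contains} $(X,y,s)$ if $X_d=0$ for $d\leqslant s$, and $\Av^{A_s,X}(gQ)\neq0$ for some point $g$. Here $X$ may be defined over an extension of $k$. Nonvanishing of an average passes to smaller subgroups. We must show that $Q$ contains a triple with $s=0$.

Since $Q$ is the colimit of its averages over congruence subgroups, it contains some $(0,0,s_1)$. We consider only triples with $s\leqslant s_1$ and with $X$ of pole order at most $s_1$.

\emph{The minimum of $s$ is attained.} By Section \ref{sss:recenter}, we may take $H$ fixed and $\tau$ in a finite set. Then there are finitely many possibilities for the numbers $r_\alpha$. Translating by $X_*(T)$, we may take $y$ in a fixed rational polytope. So only finitely many subalgebras $\fa_s$ occur.

Given one of them, the pairs $(y',s')$ whose subalgebra is contained in it form a finite union of closed rational polytopes. It follows that $Q$ contains a triple $(X,y,s)$ with $s$ minimal and with $y$ and $s$ rational. We recenter so that $y=0$, and suppose for contradiction that $s>0$.

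\emph{A new polar term.} By Section \ref{sss:fourier}, a translate of $Q$ has a nonzero average for some character of $A_{s-}$ in $\cE_s$. Translating by $U_s$, we may take this character to be $X+Yz^{-s}$, with $Y\in\fm\cap\fg_{-s}$. Let $Y=Y'+Y''$ be its Jordan decomposition, with $Y'$ semisimple. Put $X'=X+Y'z^{-s}$, and let $M'$ be the centralizer of $Y'$ in $M$.

By the graded Jacobson--Morozov theorem, there is a cocharacter $\eta$ of $(M')^\tau$ for which $Y''$ has weight $2$. Choose a maximal torus $T'$ of $(M')^\tau$ containing $\eta$. Together with $\tau$, it determines a presentation of $X'$.

\emph{Enlarging the subgroup.} Let $\fv'$ be the span of the homogeneous $a\in L\fg^{(r)}$ with $r\geqslant2s$ and $|a|_0=r/2$. It is symplectic for $\omega$, and its part $\Lambda_1$ of positive $\eta$-weight is isotropic. We have $\fv'\subset\fu_s$ and $[\fv',\fv']\subset\fa_s$.

By \eqref{e:chain}, $\fa_{s-}\oplus\Lambda_1$ is a subalgebra, and $X+Yz^{-s}$ is a character of it. Moreover, the elements $\exp(\fv')$ normalize it, and permute transitively the characters which agree with $X+Yz^{-s}$ on $\fa_{s-}$. By Section \ref{sss:fourier} again, a translate of $Q$ has a nonzero average for the character $X+Yz^{-s}$ of $\fa_{s-}\oplus\Lambda_1$.

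\emph{Lowering $s$.} Take $y'=\epsilon\eta$ and $s'=s-\epsilon'$, with $0<\epsilon'\ll\epsilon\ll1$. Let $\fa'$ be the subalgebra attached to $(X',y',s')$. The numbers $r$ for $X'$ and for $X$ differ only on $\fm$, where those for $X'$ are at most $s$.

For $r<2s$, the algebra $\fa'$ contains the elements with $|a|_0>s$, and those with $|a|_0=s$ and nonnegative $\eta$-weight. For $r\geqslant2s$, it contains those with $|a|_0>r/2$, and those with $|a|_0=r/2$ and positive $\eta$-weight. These elements span it. So $\fa'\subset\fa_{s-}\oplus\Lambda_1$, and $Y''z^{-s}$ vanishes on $\fa'$. Thus $Q$ contains $(X',y',s')$, which contradicts the minimality of $s$.
\end{proof}

\begin{cor}\label{c:exhaust}
If $Q\in\gk\dmod$ is nonzero, then $i_\chi^!Q\neq0$ for some $\chi$ over an extension of $k$.
\end{cor}

\begin{proof}
Take $X,y,g$ as in the proposition. The category $\gk\dmod^{K^+,X}$ is generated by $\on{ind}(\cU)$, so $\on{ind}^R(gQ)\in\cU\dmod$ is nonzero. The center of $U_\kappa(\fm_y)$ is a polynomial ring, and this complex has a nonzero fibre at some point of its spectrum. So, after extending scalars, it has a nonzero projection to some $\sS_{y,\xi}$. As $\on{ind}(\sS_{y,\xi})\subset\gk\dmod_\chi$ for $\chi=(X,\xi)$, we get $i^!_\chi(gQ)\neq0$, and hence $i_\chi^!Q\neq0$.
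\end{proof}

\section{Affine Harish-Chandra bimodules}\label{s:bimod}

\subsection{Bimodules as functors}

\subsubsection{} Since $\kappa_\circ-\kappa$ is integral, we may identify $D_{\kappa_\circ}(LG)$ with $D_\kappa(LG)$. The category of all affine Harish-Chandra bimodules is
\[
\HCh=\big(\widehat\fg_{\kappa^\vee}\dmod\otimes\widehat\fg_{\kappa_\circ}\dmod\big)^{LG}\simeq\Hom_{LG}(\gk\dmod,\widehat\fg_{\kappa_\circ}\dmod).
\]
Under this equivalence, the semi-infinite tensor product of bimodules is the composition of functors \cite[Section 10.1]{CD}.

\begin{lem}\label{l:functors}
The dual of $\gk\dmod_\chi$ is $\widehat\fg_{\kappa^\vee}\dmod_\chi$. Consequently,
\[
\HCh_{\chi,\phi}\simeq\Hom_{LG}(\gk\dmod_\chi,\widehat\fg_{\kappa_\circ}\dmod_\phi).
\]
\end{lem}

\begin{proof}
Dualizing $i_\chi^!$ embeds $(\gk\dmod_\chi)^\vee$ into $\widehat\fg_{\kappa^\vee}\dmod$, as the $LG$-stable subcategory generated by the duals of the compact objects of $\gk\dmod_\chi$. By Lemma \ref{l:dual}, it contains $\widehat\fg_{\kappa^\vee}\dmod_\chi$. Exchanging $\kappa$ and $\kappa^\vee$, and dualizing, gives the opposite inclusion.
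\end{proof}

\subsection{The proofs of Theorems \ref{t:hch} and \ref{t:blocks}}

\subsubsection{} Let $\sD$ be any $LG$-category. Invariants and coinvariants agree for $\Omega$, so Theorem \ref{t:loc} and Definition \ref{d:st} give
\[
\Hom_{LG}(\gk\dmod_\chi,\sD)\simeq\Hom_{LG}\big(\Ind_{K^\circ}^{LG}\on{St},\sD\big)^\Omega\simeq\big(\sD^{\mathring J,\psi,\st}\big)^\Omega .
\]
Take $\sD=\widehat\fg_{\kappa_\circ}\dmod_\phi$. By Lemma \ref{l:functors}, this identifies the two outer categories of Theorem \ref{t:hch}. Now apply Theorem \ref{t:loc} to $\sD$ itself. The result is the category of $\Omega\times\Omega_\circ$-equivariant objects in
\[
D_\kappa\big((\mathring J,\psi,\st)\backslash LG/(\mathring J_\circ,\psi_\circ,\st)\big):=D_\kappa(LG/\mathring J_\circ,\psi_\circ,\st)^{\mathring J,\psi,\st},
\]
which is the middle category. This proves Theorem \ref{t:hch}.

The equivalence is obtained by transporting equivariant functors through Theorem \ref{t:loc}, so it respects composition. When the finite groups are trivial, composition on the geometric side is the convolution of bi-Whittaker sheaves. In particular, the equivalence is monoidal for $\kappa_\circ=\kappa$ and $\phi=\chi$.

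\subsubsection{} Finally, let $\mathcal B\in\HCh$ be nonzero. Its underlying object of $\widehat\fg_{\kappa^\vee}\dmod\otimes\widehat\fg_{\kappa_\circ}\dmod$ is nonzero. So pairing the second factor with a suitable object of its dual gives a nonzero object of $\widehat\fg_{\kappa^\vee}\dmod$. By Corollary \ref{c:exhaust}, $(i_\chi^!\otimes\on{id})\mathcal B\neq0$ for some $\chi$. The same argument on the other factor gives $(i_\chi^!\otimes i_\phi^!)\mathcal B\neq0$ for some $\phi$. Together with Proposition \ref{p:link} and Corollary \ref{c:exhaust}, this proves Theorem \ref{t:blocks}.

\end{document}
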